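\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\supp}{supp}

\title{Mass of Maass Forms on Quotients of $\SL_n(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on any compact quotient of $\SL_n(\R)/\SO(n)$, $n\ge3$, the mass of a Maass form in a fixed nonempty open set is bounded below, uniformly in the spectral parameter. The parameter may approach the walls of the Weyl chamber at any rate. We also prove that for every lattice, cocompact or not, the singular part of a regular quantum limit has mass $O((\log n)^2/n)$. Hecke operators are not used. Like Kim and Miller, we combine an uncertainty principle along opposite unipotent directions with a rigidity theorem from homogeneous dynamics. To reach the walls, we construct a lift in which each root has its own Planck constant.
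\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$, let $\Gamma$ be a lattice in $G=\SL_n(\R)$, and let $Y=\Gamma\backslash G/\SO(n)$, with its volume $dy$ normalized to be a probability measure. A \emph{Maass form} is an $L^2$-normalized joint eigenfunction $\varphi$ of the invariant differential operators on $Y$. Its \emph{spectral parameter} $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$, $\sum\lambda_i=0$, is the imaginary part of its infinitesimal character. The higher rank quantum unique ergodicity problem of Silberman and Venkatesh \cite{SV07} asks whether $|\varphi|^2dy$ tends to $dy$ as $|\lambda|\to\infty$.

This paper concerns two weaker questions. Can Maass forms avoid an open set? How far from $dy$ can a limit be?

\subsection{Main results}

Our first theorem answers the first question for all compact quotients.

\begin{theorem}\label{thm:open}
Suppose that $\Gamma$ is cocompact. For each nonempty open set $U\subset Y$ there is $c_U>0$ such that every Maass form on $Y$ satisfies
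\[
\int_U|\varphi|^2\,dy\ge c_U.
\]
\end{theorem}

There is no hypothesis on $\lambda$. The gaps $\lambda_i-\lambda_{i+1}$ may have different orders of magnitude, some may stay bounded, and $\varphi$ need not be tempered.

Call a sequence of Maass forms \emph{regular} if $|\lambda|\to\infty$ and $\lambda/|\lambda|$ converges to a vector with distinct entries. For such sequences, quantum unique ergodicity on compact quotients holds up to an error that tends to zero with the rank.

\begin{theorem}\label{thm:rank}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be any lattice in $\SL_n(\R)$, and let $\nu$ be a weak-$*$ limit of $|\varphi|^2dy$ along a regular sequence. Then $\nu=c\,dy+\nu'$, where $c\ge0$ and $\nu'$ is a positive measure with
\[
\nu'(Y)\le C\,\frac{(\log n)^2}{n}.
\]
In particular, $c\ge1-C(\log n)^2/n$ if $\Gamma$ is cocompact.
\end{theorem}

We do not prove quantum unique ergodicity for any fixed $n$. Theorem~\ref{thm:rank} does not exclude escape of mass when $Y$ is noncompact, and the constant in Theorem~\ref{thm:open} is ineffective.

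\subsection{Previous results}

See \cite{No26} for a recent survey. The analogue of Theorem~\ref{thm:open} for $n=2$ is due to Dyatlov and Jin \cite{DJ18}, and was extended to variable curvature in \cite{DJN22}. Athreya, Dyatlov and Miller \cite{ADM24} treated complex hyperbolic manifolds. Kim and Miller \cite{KM25} treated real hyperbolic manifolds, using Cohen's fractal uncertainty principle \cite{Co25}. In these two papers an uncertainty principle forces the support of a semiclassical measure to contain a unipotent orbit, and Ratner's theorem identifies its closure. That closure may be a proper homogeneous subset.

In higher rank, Silberman and Venkatesh \cite{SV07} lifted the limits of regular sequences to measures on $\Gamma\backslash G$ invariant under the diagonal group $A$. They proved equidistribution of regular sequences of Hecke eigenfunctions for division algebras of prime degree \cite{SV19}. For sequences that are not regular, Silberman \cite{Si15} constructed a lift invariant under a proper subgroup of $A$. Equidistribution on average, in the Benjamini--Schramm limit, is proved in \cite{BMMP26}.

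The closest work to ours is that of Anantharaman and Silberman \cite{AS13}, on regular sequences and cocompact lattices. They obtain $c\ge1/4$ for $n=3$. For lattices from division algebras over $\mathbb Q$ they obtain $c\ge(\frac{n+1}2-t)/(n-t)$, where $t$ is the largest proper divisor of $n$; this bound is at most $1/2$. For a general lattice with $n\ge4$, their entropy bound allows all the mass to lie on closed orbits of large subgroups such as $\mathrm{GL}_{n-1}(\R)$.

Several ideas below are borrowed. The strategy comes from \cite{ADM24,DJ18}; \cite{KM25} also pairs an uncertainty principle with a rigidity theorem. Faure and Nonnenmacher \cite{FN04} bounded the weight of scars of cat maps by comparing times one Ehrenfest time apart. The inequality \eqref{eq:U} is a form of the plurisubharmonicity of Husimi functions. Our vectors are microlocalized in the sense of Nelson and Venkatesh \cite{NV21}, and Step 1 in \S\ref{sec:compare} is the argument of \cite{SV07,Si15}. The rigidity theorem is due to Einsiedler, Katok and Lindenstrauss \cite{EK03,EKL06}.

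\subsection{Proof outline}

We lift $|\varphi|^2$ to a density $m$ on $\Gamma\backslash G$ with an $A$-invariant limit $\mu$. Each point $x$ determines a partition of $\{1,\dots,n\}$, in which $i\sim k$ when $\mu$ is not atomic along the unipotent direction $E_{ik}$ at $x$. By rigidity, the points with only one class carry a multiple of Haar measure.

Choose $x$ at random with density $m$, and consider the partition at $xe^{-t}$. This makes sense while $t_i-t_k\le\frac12\log|\lambda_i-\lambda_k|$ for all $i,k$ with large gap. As in \cite{KM25}, a state cannot be thin along a unipotent direction at one end of this range and along the opposite direction at the other end. Here this says that $i\sim k$ on one of the two faces where $|t_i-t_k|$ is maximal. In \cite{KM25} thin means porous. For us it means atomic, so an elementary inequality replaces the fractal uncertainty principle.

In higher rank many roots can be extremal at once, and this is what removes the proper homogeneous subsets. For Theorem~\ref{thm:open}, given a partition with several classes, we find $t$ such that this partition at $t$ forces a single class at $-t$. For Theorem~\ref{thm:rank} we use all the vertices of the range together.

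\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{sec:prelim} recalls spherical representations and measure rigidity.
\item \S\ref{sec:lift} constructs the lift.
\item \S\ref{sec:UP} proves the uncertainty principle.
\item \S\ref{sec:open} and \S\ref{sec:rank} prove Theorems~\ref{thm:open} and~\ref{thm:rank}, assuming Lemma~\ref{lem:compare}.
\item \S\ref{sec:compare} proves Lemma~\ref{lem:compare}, which compares the lift with $\varphi$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Put $K=\SO(n)$, $[n]=\{1,\dots,n\}$ and $X=\Gamma\backslash G$. Integrals over $X$ are taken against the Haar probability measure unless another measure is shown. The group $G$ acts on functions by right translation, so elements of its Lie algebra are vector fields on $X$.

Let $A$ be the group of positive diagonal matrices in $G$. We identify its Lie algebra $\fa$ with $\R^n/\R(1,\dots,1)$, so that the indicator $\one_W$ of $W\subset[n]$ lies in $\fa$. A root is a pair $\alpha=(i,k)$ with $i\ne k$. It is positive if $i<k$. We write $-\alpha=(k,i)$, $\alpha(t)=t_i-t_k$, and $E_\alpha$ for the elementary matrix. For $t\in\fa$ put
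\begin{equation}\label{eq:Ft}
F_t(x)=F(xe^{-t}),\qquad\text{so that}\qquad E_\alpha F_t=e^{\alpha(t)}(E_\alpha F)_t.
\end{equation}
A \emph{standard Levi subgroup} $L$ is the block diagonal subgroup given by a division of $[n]$ into intervals. The center of its Lie algebra $\fl$ is denoted by $\fa_L$.

Most objects depend on the index $j$ of a sequence, which we suppress. We pass to subsequences freely.

\subsection{Spherical representations}

A Maass form generates an irreducible subrepresentation $\pi\subset L^2(X)$. Write $\lambda(Z)=\sum\lambda_iZ_{ii}$ for a matrix $Z$. We use the following consequence of the reduction to real infinitesimal character \cite[Theorem 16.10]{Kn86}, induction in stages, and Frobenius reciprocity.

\emph{Let $L$ be a standard Levi subgroup containing the centralizer of $\lambda$. Then $\pi$ is unitarily induced, through the block upper triangular subgroup, from an irreducible unitary representation $\sigma$ of $L$ with a $(K\cap L)$-fixed unit vector $v$. The algebra $\fa_L$ acts in $\sigma$ by $i\lambda$, and the infinitesimal character of $\sigma$ is $i\lambda+O(1)$.}

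The last assertion is the boundedness of the real part of the parameter of a unitary spherical representation; see \cite[Theorem 2.7]{SV07}.

Put $\sigma'(Z)=\sigma(Z)-i\lambda(Z)$ for $Z\in\fl$. Let $\mathcal V_M$ be the span of the vectors $\sigma(Z_1)\cdots\sigma(Z_l)v$ with $l\le M$. Let $\Delta-1$ be the largest value of $|\lambda_i-\lambda_k|$ with $i,k$ in one block of $L$. Then
\begin{equation}\label{eq:sph}
\|\sigma'(Z)w\|\le C(\Delta+M)|Z|\,\|w\|,\qquad Z\in\fl,\quad w\in\mathcal V_M.
\end{equation}
Indeed, $\sigma'$ vanishes on $\fa_L$, and $\lambda=O(\Delta)$ on $[\fl,\fl]$. The sum of the squares of an orthonormal basis of $[\fl,\fl]$ is a linear combination of the Casimir operators of $[\fl,\fl]$ and of $K\cap L$. The first is a scalar of size $O(\Delta^2)$, and the second is $O(M^2)$ on $\mathcal V_M$.

\subsection{Measure rigidity}

Call a partition of $[n]$ \emph{proper} if it has at least two classes.

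\begin{theorem}[\cite{EK03,EKL06}]\label{thm:rigid}
Let $\mu$ be a finite $A$-invariant measure on $X$. There are a conull set $X'$ and a Borel map $x\mapsto\cP(x)$ to the partitions of $[n]$, which is $A$-invariant modulo null sets, such that:
\begin{enumerate}
\item[(a)] The restriction of $\mu$ to the set where $\cP(x)$ is not proper is a multiple of Haar measure.
\item[(b)] If $\mu$ is invariant under $\exp(\R E_{ik})$, then $i\sim k$ in $\cP(x)$ almost everywhere.
\item[(c)] Let $W\subset[n]$ and $u=\exp\sum_{i\in W,\,k\notin W}u_{ik}E_{ik}$. If $x,xu\in X'$, then $u_{ik}=0$ whenever $i\not\sim k$ in $\cP(x)$.
\end{enumerate}
\end{theorem}

We explain how to read this from the references; see also \cite[\S\S6--9]{EL10}. For $i\ne k$, declare $i\sim k$ if the leafwise measure at $x$ along $\exp(\R E_{ik})$ is not a point mass. These leafwise measures agree almost everywhere with those of the $A$-ergodic components, so one may assume that $\mu$ is ergodic.

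The high entropy theorem of \cite{EK03} says that if $i,l,k$ are distinct, $i\sim l$ and $l\sim k$, then $\mu$ is invariant under $\exp(\R E_{ik})$. This gives transitivity and, since $n\ge3$, part (a). Symmetry follows from transitivity and the entropy formula, because $a$ and $a^{-1}$ have the same entropy \cite[\S3]{EKL06}. Part (b) holds because invariance makes the leafwise measure Haar. For (c), the leafwise measure along the group of all such $u$ is the product of the leafwise measures of its root subgroups \cite{EK03}. Its support contains $u$ by properties (2) and (3) in \cite[\S2.1]{EKL06}.

\section{A lift with several Planck constants}\label{sec:lift}

\subsection{Gaussian vectors}

Fix a sequence of Maass forms with $|\lambda|\to\infty$. For $\alpha=(i,k)$ put $\ell_\alpha=|\lambda_i-\lambda_k|$. Along a subsequence there are standard Levi subgroups
\[
G=L_0\supsetneq L_1\supsetneq\dots\supsetneq L_D=L
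\]
and numbers $h_d\to0$, $1\le d\le D$, with $h_d/h_{d+1}\to0$, such that:
\begin{itemize}
\item $h_d\ell_\alpha\to c_\alpha\in(0,\infty)$ if $\alpha$ is a root of $L_{d-1}$ but not of $L_d$;
\item $\ell_\alpha$ is bounded if $\alpha$ is a root of $L$.
\end{itemize}
Let $\Phi$ be the set of roots that are not roots of $L$, and let $\Phi^+$ consist of the positive ones. Put
\[
P_\alpha=\ell_\alpha^{-1/2}E_\alpha,\qquad\alpha\in\Phi.
\]
For a regular sequence, $D=1$ and $L$ is the diagonal group.

Let $\sigma_d$ and $v_d$ be the representation and the vector attached to $L_d$. Thus $\sigma_0=\pi$ and $v_0=\varphi$. Write $\sigma=\sigma_D$ and $v=v_D$. Decompose $\fl_{d-1}=\bar\fn_d\oplus\fl_d\oplus\fn_d$ into block lower triangular, block diagonal and block upper triangular parts. Restricting sections to $\exp\bar\fn_d$ identifies $\sigma_{d-1}$ with $L^2(\bar\fn_d)\otimes\sigma_d$. We use coordinates $x=\sum x_\alpha E_{-\alpha}$ on $\bar\fn_d$.

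In this model $L_d$ acts by $\omega_d\otimes\sigma_d$, where $\omega_d(l)$ is the unitary substitution $x\mapsto\Ad(l^{-1})x$. For $Z\in\fl_{d-1}$, let $Z_x^-$ and $Z_x^0$ be the components of $\Ad(e^{-x})Z$ in $\bar\fn_d$ and $\fl_d$. Then
\begin{equation}\label{eq:model}
\sigma_{d-1}(Z)=-R(Z_x^-)+(\rho_d+\sigma_d)(Z_x^0).
\end{equation}
Here $\rho_d$ is a fixed linear form, and $R(E_{-\alpha})=\partial_{x_\alpha}+O(x)\partial_x$ is the left-invariant vector field on $\exp\bar\fn_d$. The coefficients are polynomial in $x$. Hence, by truncation, a Schwartz function tensored with a smooth vector is a smooth vector.

We now rescale by $y_\alpha=\ell_\alpha^{1/2}x_\alpha$. This gives
\[
\pi=L^2(\R^{\Phi^+})\otimes\sigma.
\]
Let $f=f_1\otimes\dots\otimes f_D$ be the normalized Gaussian proportional to $e^{-|y|^2/2}$. Our lift of $\varphi$ is
\[
\psi=f\otimes v\in\pi\subset L^2(X).
\]

Call a sequence $w\in\sigma$ \emph{tame} if $\|\sigma'(Z_1)\cdots\sigma'(Z_l)w\|$ is bounded for each fixed choice of $l\ge0$ and $Z_1,\dots,Z_l\in\fl$. By \eqref{eq:sph}, $v$ is tame. So is its translate by any fixed element of $L$, because $\lambda$ is bounded on $[\fl,\fl]$. A sequence in $\pi$ is \emph{tame} if it is a finite sum of terms $p(y)f\otimes w$, with $p$ a fixed polynomial and $w$ tame. The same definition applies to each $\sigma_d$.

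\begin{lemma}\label{lem:heis}
For $\alpha\in\Phi^+$ and $t\in\fa_L$,
\begin{gather*}
\pi(E_\alpha)=i\ell_\alpha^{1/2}y_\alpha+O(1),\qquad
\pi(E_{-\alpha})=-\ell_\alpha^{1/2}\partial_{y_\alpha}+O(1),\\
\pi(t)=i\lambda(t)+\sum_{\alpha\in\Phi^+}\alpha(t)\big(y_\alpha\partial_{y_\alpha}+\tfrac12\big),
\end{gather*}
where $O(1)$ denotes an operator that preserves tame sequences.
\end{lemma}

\begin{proof}
The last formula follows from the description of the $\omega_d$. We prove the first two for each $\sigma_d$, by descending induction. Suppose that they hold for $\sigma_d$, and put $h=h_d$. The generators of $\omega_d$ are $O(1)$, so the formulas persist in $\sigma_{d-1}$ for the roots of $L_d$.

On tame sequences we have $x=O(h^{1/2})$ and $\partial_x=O(h^{-1/2})$ for $x\in\bar\fn_d$. By induction, $\sigma_d'(Z)=O(h^{-1/2})$ for $Z\in\fl_d$. Also $\lambda=O(h^{-1})$ on $[\fl_{d-1},\fl_{d-1}]$. Let $E_\alpha\in\fn_d$. For $Z=E_{-\alpha}$, formula \eqref{eq:model} gives $-\partial_{x_\alpha}+O(x)\partial_x$. For $Z=E_\alpha$ we have $\Ad(e^{-x})Z=E_\alpha+[E_\alpha,x]+O(x^2)$. So $Z_x^-$ and $Z_x^0$ are $O(x)$, and $\lambda(Z_x^0)=\ell_\alpha x_\alpha+O(x^2/h)$. Thus \eqref{eq:model} gives $i\ell_\alpha x_\alpha+O(1)$.
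\end{proof}

\subsection{Admissible densities}

We record the two properties of $|\psi|^2$ on which the uncertainty principle rests.

\begin{definition}
A sequence of smooth probability densities $m$ on $X$, with integrable derivatives, is \emph{admissible} if the following hold for large $j$. First, for all $t\in\fa_L$,
\begin{equation}\label{eq:H}
\Big\|tm-\frac12\sum_{\alpha\in\Phi}\alpha(t)P_\alpha^2m\Big\|_{L^1}\le\sum_{\alpha\in\Phi}|\alpha(t)|\,\ell_\alpha^{-1/4}.
\end{equation}
Second, there is a function $e\ge0$ with $\|e\|_{L^1}\to0$ such that, for all $\alpha\in\Phi$ and $q,q'\in\R$,
\begin{equation}\label{eq:U}
\tfrac12m+\tfrac14(P_\alpha^2+P_{-\alpha}^2)m+qP_\alpha m+q'P_{-\alpha}m+(q^2+q'^2)m\ge-(1+|q|+|q'|)e.
\end{equation}
\end{definition}

Finite convex combinations of admissible sequences are admissible.

\begin{lemma}\label{lem:adm}
If $w\in\sigma$ is a tame sequence of unit vectors, then $m=|f\otimes w|^2$ is admissible.
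\end{lemma}

\begin{proof}
Fix $\alpha\in\Phi^+$. Regard $\xi=f\otimes w$, $\xi_1=y_\alpha f\otimes w$ and $\xi_2=y_\alpha^2f\otimes w$ as functions on $X$. By Lemma~\ref{lem:heis}, up to $O(\ell_\alpha^{-1/2})$ in $L^2$,
\[
P_\alpha\xi=i\xi_1,\qquad P_{-\alpha}\xi=\xi_1,\qquad P_\alpha^2\xi=-\xi_2,\qquad P_{-\alpha}^2\xi=\xi_2-\xi.
\]
Therefore, up to $O(\ell_\alpha^{-1/2})$ in $L^1$,
\begin{align*}
P_\alpha m&=2\operatorname{Re}(i\bar\xi\xi_1),&
(P_\alpha^2-P_{-\alpha}^2)m&=2m-4\operatorname{Re}(\bar\xi\xi_2),\\
P_{-\alpha}m&=2\operatorname{Re}(\bar\xi\xi_1),&
(P_\alpha^2+P_{-\alpha}^2)m&=4|\xi_1|^2-2m.
\end{align*}
By the last formula of Lemma~\ref{lem:heis}, the root $\alpha$ contributes $\alpha(t)(m-2\operatorname{Re}(\bar\xi\xi_2))$ to $tm$. This proves \eqref{eq:H}. Up to the permitted error, the left side of \eqref{eq:U} equals $|\xi_1+(q'-iq)\xi|^2$. The inequality for $-\alpha$ is the same one with $q$ and $q'$ exchanged.
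\end{proof}

The next lemma says that $\psi$ is indeed a lift of $\varphi$. It is proved in \S\ref{sec:compare}.

\begin{lemma}\label{lem:compare}
For every $K$-invariant $F\in C_c^\infty(X)$ we have $\int F|\psi|^2-\int F|\varphi|^2\to0$.
\end{lemma}

\section{An uncertainty principle along root directions}\label{sec:UP}

In this section $m$ is an admissible sequence with weak-$*$ limit $\mu$.

\subsection{Propagation to the Ehrenfest time}

Call a sequence $t\in\fa_L$ \emph{allowed} if the limit
\[
\kappa_\alpha=\lim e^{\alpha(t)}\ell_\alpha^{-1/2}
\]
exists and is finite for every $\alpha\in\Phi$. Then $-t$ is also allowed, and $|\alpha(t)|\le\frac12\log\ell_\alpha+O(1)$. We say that $\alpha$ is \emph{critical} for $t$ if $\kappa_\alpha>0$.

Two roots $(i,l)$ and $(l,k)$ cannot both be critical. Otherwise $t_i-t_k\to\infty$, so $(i,k)\in\Phi$ and $\ell_{il}\ell_{lk}=O(\ell_{ik})$, which contradicts $\ell_{ik}\le\ell_{il}+\ell_{lk}$. Let $W=W(t)$ be the set of first indices of the critical roots. It is a union of blocks of $L$, so $\one_W\in\fa_L$. All critical roots lie in $W\times W^c$, so their root vectors commute. Put
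\[
u(z)=\exp\sum_{\alpha\text{ critical}}\kappa_\alpha z_\alpha E_\alpha,
\]
where the $z_\alpha$ are independent centered Gaussian variables of variance $\frac12$.

\begin{lemma}\label{lem:heat}
If $t$ is allowed and $F\in C_c^\infty(X)$, then
\[
\int F_t\,m\longrightarrow\int\E\,F(xu(z))\,d\mu(x).
\]
In particular, $\mu$ is invariant under $\exp\fa_L$.
\end{lemma}

\begin{proof}
For $0\le\tau\le1$ put $\gamma_\alpha(\tau)=e^{2\tau\alpha(t)}/(4\ell_\alpha)$. Let $F^\tau(x)$ be the expectation of $F(x\exp\sum\eta_\alpha E_\alpha)$, where $\alpha$ runs over the critical roots and the $\eta_\alpha$ are independent centered Gaussians of variance $2(\gamma_\alpha(1)-\gamma_\alpha(\tau))$. The derivatives of $F^\tau$ on $X$ are bounded uniformly in $\tau$ and $j$, and
\[
\partial_\tau F^\tau=-\sum_{\alpha\text{ critical}}\gamma_\alpha'(\tau)E_\alpha^2F^\tau.
\]
Integrate by parts and use \eqref{eq:Ft} and \eqref{eq:H}. The critical terms cancel, leaving
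\[
\frac d{d\tau}\int(F^\tau)_{\tau t}\,m
=\sum_{\alpha\text{ not critical}}\gamma_\alpha'(\tau)\int(E_\alpha^2F^\tau)_{\tau t}\,m
+O\Big(\sum_{\alpha\in\Phi}\ell_\alpha^{-1/4}\log\ell_\alpha\Big).
\]
If $\alpha$ is not critical, then $\int_0^1|\gamma_\alpha'|=|\gamma_\alpha(1)-\gamma_\alpha(0)|\to0$. Hence $\int F_t\,m=\int F^0m+o(1)$. Finally, $F^0$ converges uniformly to $\E F(xu(z))$, which vanishes at infinity. The last assertion is the case of constant $t$.
\end{proof}

\subsection{Random partitions}\label{sec:random}

Assume from now on that $\mu$ is $A$-invariant. For a proper partition $c$ put $X_c=\{x:\cP(x)=c\}$. Choose nonnegative $\chi_c^N\in C_c^\infty(X)$ with $\sum_c\chi_c^N\le1$ and $\chi_c^N\to\one_{X_c}$ in $L^1(\mu)$ as $N\to\infty$. To the partition with one class we assign the function $1-\sum_c\chi_c^N$.

We write $\Lim$ for the iterated limit in which first $j\to\infty$, then $s\to\infty$, and then $N\to\infty$, each along a fixed nonprincipal ultrafilter on $\mathbb N$. Given a finite family of allowed sequences $t$, define random partitions $\cP_t$ by the joint law
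\begin{equation}\label{eq:law}
\Prob(\cP_t=c_t\text{ for all }t)=\Lim\int\prod_t\big(\chi_{c_t}^N\big)_{t-s\one_{W(t)}}\,m.
\end{equation}
Subtracting $s\one_{W(t)}$ from $t$ multiplies each $\kappa_\alpha$ by $e^{-s}$. So Lemma~\ref{lem:heat} gives
\begin{equation}\label{eq:marginal}
\Prob(\cP_t=c)=\mu(X_c)\qquad\text{for every $t$ and every proper $c$.}
\end{equation}

\begin{proposition}\label{prop:UP}
Suppose that $\alpha=(i,k)$ is critical for $t$ and that $-\alpha$ is critical for $t'$. Then, almost surely, $i\sim k$ in at least one of $\cP_t$ and $\cP_{t'}$.
\end{proposition}

\begin{proof}
Let $X_\alpha$ be the union of the $X_c$, and $\chi$ the sum of the $\chi_c^N$, over the partitions $c$ that separate $i$ from $k$. Put $W=W(t)$ and
\[
g=\chi_{t-s\one_W},\qquad g'=\chi_{t'-s\one_{W(t')}}.
\]
We must show that $\Lim\int gg'm=0$.

1. If $xu(z)=x'u(z')$ with $x,x'\in X_\alpha\cap X'$, then $z_\alpha=z_\alpha'$ by Theorem~\ref{thm:rigid}(c). So, for $x$ in a $\sigma$-compact conull subset of $X_\alpha$, the variable $z_\alpha$ is a Borel function of $xu(z)$. Given $\varepsilon>0$, we can therefore choose a real $q\in C_c^\infty(X)$ with
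\[
\int_{X_\alpha}\E\big(z_\alpha-q(xu(z))\big)^2\,d\mu(x)\le\varepsilon.
\]
For a bounded function $w$ put
\[
J(w)=\int w\,\big(\tfrac12-P_\alpha q_t+q_t^2\big)\,m.
\]
By \eqref{eq:Ft} and Lemma~\ref{lem:heat}, as $j\to\infty$,
\[
J(g)\longrightarrow\int\E\Big[\chi\big(xe^{s\one_W}u(e^{-s}z)\big)\,\big(\tfrac12-\kappa_\alpha E_\alpha q+q^2\big)(xu(z))\Big]d\mu(x).
\]
Both $\mu$ and $X_\alpha$ are $A$-invariant. Hence replacing the first factor by $\one_{X_\alpha}(x)$ costs $O_{q,N}(e^{-s})+O_q(\|\chi-\one_{X_\alpha}\|_{L^1(\mu)})$. Gaussian integration by parts gives
\[
\E\big[\kappa_\alpha(E_\alpha q)(xu(z))\big]=2\,\E\big[z_\alpha q(xu(z))\big].
\]
Since $\E z_\alpha^2=\frac12$, we conclude that $\Lim J(g)\le\varepsilon$. In the same way we choose $q'$ and define $J'$ for $-\alpha$ and $t'$, with $\Lim J'(g')\le\varepsilon$.

2. Let $w$ be one of $gg'$, $g(1-g')$ and $(1-g)g'$. It is nonnegative and compactly supported. By \eqref{eq:Ft}, $P_{\pm\alpha}w$ and $P_{\pm\alpha}^2w$ are uniformly $O_N(e^{-s})+o(1)$.

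Apply \eqref{eq:U} at each point $x$ with the numbers $q_t(x)$ and $q'_{t'}(x)$, multiply by $w$, and integrate by parts. Terms with a derivative on $w$ vanish in the limit, so
\[
\Lim\Big(J(w)+J'(w)-\frac12\int wm\Big)\ge0.
\]
Replacing one of the two numbers by $0$ gives $\Lim J(w)\ge0$ and $\Lim J'(w)\ge0$. Therefore
\[
\frac12\Lim\int gg'm\le\Lim\big(J(gg')+J'(gg')\big)\le\Lim\big(J(g)+J'(g')\big)\le2\varepsilon.
\]
The left side does not depend on $\varepsilon$, so it vanishes.
\end{proof}

\section{Proof of Theorem~\ref{thm:open} up to Lemma~\ref{lem:compare}}\label{sec:open}

Let $X$ be compact, and suppose that $\int_U|\varphi|^2\to0$ along a sequence of Maass forms. Maass forms with bounded $\lambda$ span a finite-dimensional space of real-analytic functions. Hence $|\lambda|\to\infty$, and \S\ref{sec:lift} applies. Let $\Omega\subset X$ be the preimage of $U$.

\subsection{Bounded gaps}

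Lemma~\ref{lem:heat} gives invariance only under $\exp\fa_L$. We obtain the remaining invariance by averaging. Let $L^\circ$ be the identity component of $L$, and let $L^+\subset L^\circ$ consist of the upper triangular matrices with positive diagonal.

\begin{lemma}\label{lem:average}
Along a subsequence, there is an admissible sequence whose limit $\mu$ is an $L^+$-invariant probability measure with $\mu(\Omega)=0$.
\end{lemma}

\begin{proof}
We may assume that $|\psi|^2\to\mu_0$. By Lemma~\ref{lem:compare}, $\Omega$ is contained in $O=X\setminus\supp\mu_0$.

1. \emph{The set $O$ is $L^\circ$-invariant.} It is invariant under $\exp\fa_L$ by Lemma~\ref{lem:heat}. Let $Z\in[\fl,\fl]$ with $|Z|\le1$. It acts in $\pi$ as the sum of $\sigma(Z)$ and a quadratic expression in $y,\partial_y$ with bounded coefficients. By \eqref{eq:sph} and the corresponding bound for Hermite functions, $\|Z^l\psi\|\le C^ll!$ uniformly in $j$.

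For real $\chi\in C_c^\infty(O)$ and smooth $w$,
\[
\|\chi Zw\|^2\le\|\chi^2w\|\,\|Z^2w\|+\|(Z\chi^2)w\|\,\|Zw\|.
\]
As $\psi\to0$ in $L^2_{\rm loc}(O)$, induction gives $Z^l\psi\to0$ in $L^2_{\rm loc}(O)$ for each $l$. Summing the exponential series, $\pi(e^{\tau Z})\psi\to0$ there for $|\tau|<1/C$. Thus $Oe^{\tau Z}\subset O$, which proves the claim.

2. \emph{Each $L^\circ$-translate of $\mu_0$ is the limit of an admissible sequence.} Fix $l\in L^\circ$ and put $w=\sigma(l)v$. For $F\in C^\infty(X)$, consider the bounded forms
\[
(a,a')\mapsto\int F\,(a\otimes w)\,\overline{(a'\otimes w)}
\]
on $L^2(\R^{\Phi^+})$. Since $P_\alpha F\to0$ uniformly, Lemma~\ref{lem:heis} shows that any weak limit of these forms commutes with all $y_\alpha$ and $\partial_{y_\alpha}$ on Hermite functions. It is therefore a scalar.

Now $\pi(l)\psi=a\otimes w$, where the unit vectors $a$ range over a compact family of Gaussians. It follows that $|\pi(l)\psi|^2$ and $|f\otimes w|^2$ have the same limit. The second sequence is admissible by Lemma~\ref{lem:adm}.

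3. The group $L^+$ is solvable, hence amenable. So the closed convex hull of the $L^+$-orbit of $\mu_0$ contains an invariant measure $\mu$. By Step 1, $\mu(\Omega)=0$. By Step 2, each finite convex combination of translates of $\mu_0$ is the limit of an admissible sequence. A diagonal argument completes the proof.
\end{proof}

\subsection{Choice of the propagation time}

\begin{lemma}\label{lem:tree}
Let $I\subset[n]$ be a union of blocks of $L$, with $I\ne\emptyset,[n]$. Along a subsequence, there are an allowed sequence $t$ and a spanning tree on the set of blocks with the following property. Each edge joins a block $a\subset I$ to a block $b\subset I^c$, and all roots in $a\times b$ are critical for $t$.
\end{lemma}

\begin{proof}
For distinct blocks $a,b$ put $\delta(a,b)=\frac12\log(1/h_d)$, where $L_d$ is the first of our Levi subgroups that separates them. For large $j$ this is a metric. Moreover $\frac12\log\ell_\alpha=\delta(a,b)+O(1)$ for $\alpha\in a\times b$. So it suffices to find a $1$-Lipschitz function $t$ on the blocks for which the pairs $a\subset I$, $b\subset I^c$ with $t_a-t_b=\delta(a,b)$ form a connected graph. Call such pairs \emph{tight}.

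Start with one tight pair, and add the other blocks one at a time. For a new block $a\subset I$ put
\[
t_a=\min\big(t_b+\delta(a,b)\big),
\]
the minimum being taken over the earlier blocks $b\subset I^c$. Then $a$ has a tight partner $b$.

Let $c$ be any earlier block. We have $t_c\le t_b+\delta(b,c)\le t_a+\delta(a,c)$. The opposite inequality $t_a\le t_c+\delta(a,c)$ holds by definition if $c\subset I^c$. If $c\subset I$, then $c$ has an earlier tight partner $b'$, and
\[
t_a\le t_{b'}+\delta(a,b')\le t_c+\delta(a,c).
\]
So $t$ is still $1$-Lipschitz. A new block $b\subset I^c$ is treated symmetrically, with $t_b=\max(t_a-\delta(a,b))$ over the earlier $a\subset I$. Finally, pass to a subsequence on which the tree is constant and the limits $\kappa_\alpha$ exist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Take $\mu$ from Lemma~\ref{lem:average}. It is $A$-invariant and vanishes on an open set. By Theorem~\ref{thm:rigid}(a), $\cP(x)$ is proper almost everywhere. By part (b), each block of $L$ lies in one class of $\cP(x)$ almost everywhere. By \eqref{eq:marginal}, each random partition $\cP_t$ has these two properties almost surely.

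Choose a proper partition $c$ with $\mu(X_c)>0$, and let $I$ be one of its classes. Take $t$ from Lemma~\ref{lem:tree}, and apply \S\ref{sec:random} to $t$ and $-t$. The event $\cP_t=c$ has positive probability. On this event, the two ends of every edge of the tree are separated in $\cP_t$. By Proposition~\ref{prop:UP}, they are almost surely joined in $\cP_{-t}$. Since the tree is spanning, $\cP_{-t}$ then has only one class. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:rank} up to Lemma~\ref{lem:compare}}\label{sec:rank}

Now $\Gamma$ is any lattice and the sequence is regular. Put $h=h_1$ and $m=|\psi|^2$, and let $\mu$ be a limit of $m$. It is $A$-invariant by Lemma~\ref{lem:heat}, and it projects to $\nu$ by Lemma~\ref{lem:compare}. By Theorem~\ref{thm:rigid}(a), it suffices to prove that
\[
p:=\mu\{x:\cP(x)\text{ is proper}\}\le C(\log n)^2/n.
\]
Since $p\le1$, we may assume that $n$ is large.

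For $W\subset[n]$, the sequence $\frac12\log(1/h)\one_W$ is allowed, and its set of critical roots is $W\times W^c$. Let $\cP_W$ be the random partitions attached to these $2^n$ sequences by \eqref{eq:law}.

\subsection{Correlations}

\begin{lemma}\label{lem:bochner}
Let $Q$ be a set of proper partitions. There is a positive measure $\varrho$ on $\{\zeta\in(\R/2\pi\mathbb Z)^n:\sum\zeta_k=0\}$, of mass $\mu\{\cP\in Q\}$, such that
\[
\Prob(\cP_W\in Q,\ \cP_{W'}\in Q)=\int e^{i\zeta\cdot(\one_W-\one_{W'})}\,d\varrho(\zeta)\qquad\text{for all }W,W'\subset[n].
\]
\end{lemma}

\begin{proof}
The limit of $h\lambda$ has distinct entries. So there are real symmetric polynomials $R_t$ on $\fa^*$, linear in $t\in\fa$, of bounded degree and with bounded coefficients, such that $R_t(h\lambda)=0$ and $dR_t(h\lambda)=t$.

Let $z_t$ be the element of the center of the enveloping algebra that acts by $ih^{-1}R_t(h\lambda')$ in infinitesimal character $i\lambda'$. It is skew-symmetric, so it acts by imaginary scalars in a direct integral decomposition of $L^2(X)$. Thus $V(t)=\exp z_t$ is a unitary representation of $\fa$. Here $\sigma$ is a unitary character, so $\pi$ has infinitesimal character exactly $i\lambda$, and $z_t\psi=0$.

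Expand $z_t$ in a Poincar\'e--Birkhoff--Witt basis. By the Harish-Chandra isomorphism, the part without root vectors is the above polynomial, shifted by the half-sum of the positive roots. Every other monomial has weight zero, so it contains at least two root vectors. Write each $H\in\fa$ as $i\lambda(H)+H'$. Then
\[
z_t=t-i\lambda(t)+b_0+\sum_{\alpha\in\Phi^+}b_\alpha P_{-\alpha}P_\alpha+h^{1/2}\mathcal R,
\]
where $b_0,b_\alpha$ are bounded and $\mathcal R$ is a polynomial in the $H'$ and $P_\alpha$ with bounded coefficients. By Lemma~\ref{lem:heis}, any word in the $H'$ and $P_\alpha$ maps $\psi$ to a bounded sequence.

Let $F\in C_c^\infty(X)$, $t=\one_W$ and $0\le\tau\le S:=\frac12\log(1/h)-s$. Derivatives of $F_{\tau t}$ along $\fa$ are bounded. Any derivative that also involves some $P_\alpha$ is $O(h^{1/2}e^\tau)$. Hence
\[
z_t(F_{\tau t}\psi)=[z_t,F_{\tau t}]\psi=(tF_{\tau t})\psi+O_{L^2}(h^{1/2}e^\tau).
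\]
Since $\partial_\tau F_{\tau t}=-tF_{\tau t}$, the $\tau$-derivative of $V(\tau t)(F_{\tau t}\psi)$ is $O(h^{1/2}e^\tau)$. Integrating,
\[
F_{S\one_W}\psi=V(-S\one_W)(F\psi)+O_{L^2}(e^{-s}).
\]
Take $F=\sum_{c\in Q}\chi_c^N$. The $n$ commuting unitary operators $V(-S\one_{\{k\}})$ have product $1$. Let $\varrho$ be the $\Lim$ of their joint spectral measures at the vector $F\psi$. Its mass is $\mu\{\cP\in Q\}$, and the formula follows from \eqref{eq:law} and \eqref{eq:marginal}.
\end{proof}

In the rest of this section all constants are absolute.

\subsection{A tournament}

By Proposition~\ref{prop:UP}, almost surely each pair $\{i,k\}$ can be given an orientation $i\to k$ such that
\begin{equation}\label{eq:tour}
i\sim k\text{ in }\cP_W\quad\text{whenever } i\in W,\ k\notin W.
\end{equation}
Indeed, if both orientations failed, the two sets witnessing this would contradict the proposition. We obtain a random tournament on $[n]$.

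Choose a random set $W$, independent of the partitions, as follows. Pick $\theta$ uniformly in $[\frac14,\frac34]$, and then put each index in $W$ independently with probability $\theta$.

\begin{lemma}\label{lem:graph}
There is an integer $b=O(\log n)$ with the following property. Each tournament on $[n]$ has a set $\mathcal J$ of at most $b$ vertices such that, with probability at least $1-1/n$, all vertices outside $\mathcal J$ lie in one component of the undirected graph formed by the edges $i\to k$ with $i\in W$, $k\notin W$.
\end{lemma}

\begin{proof}
Let $M=\lceil C\log n\rceil$, and let $\mathcal J$ consist of the vertices with in-degree or out-degree at most $4M$. A tournament on $l$ vertices has a vertex of out-degree at least $(l-1)/2$, and likewise for in-degree. Hence $|\mathcal J|\le b:=16M+2$.

Fix distinct $i,k\notin\mathcal J$. There are $M$ disjoint quadruples $\{x,y,x',y'\}$, avoiding $i$ and $k$, such that $x,y$ are out-neighbors of $i$ and $x',y'$ are in-neighbors of $k$. Label them so that $x\to y$ and $x'\to y'$. Depending on the orientation of $\{x,y'\}$, the tournament contains one of the paths
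\[
i\to x\leftarrow y'\to k,\qquad i\to y\leftarrow x\to y'\leftarrow x'\to k.
\]
Condition on $\theta$ and on the event $i\in W$, $k\notin W$. The $M$ paths belong to our graph independently, each with probability at least $4^{-4}$.

So, except with probability $n^2(1-4^{-4})^M$, every vertex of $W\setminus\mathcal J$ is connected to every vertex of $W^c\setminus\mathcal J$. Both sets are nonempty except with probability $2(3/4)^{n-b}$. The lemma follows if $C$ and $n$ are large.
\end{proof}

Let $Q_i$ be the set of partitions having a class whose complement is nonempty, has at most $b$ elements, and has least element $i$. Since $n>2b$, the sets $Q_i$ are disjoint. Put $p_i=\mu\{\cP\in Q_i\}$, so that $\sum p_i\le p$. Let $q_i$ be the probability over $W$ that $\cP_W\in Q_i$, with all the partitions held fixed.

Suppose that the event of Lemma~\ref{lem:graph} occurs and that $\cP_W$ is proper. Then \eqref{eq:tour} shows that $\cP_W\in Q_i$ for some $i\in\mathcal J$. By \eqref{eq:marginal}, it follows that $\E\sum_{i\in\mathcal J}q_i\ge p-1/n$. We may assume that $p\ge2/n$. The Cauchy--Schwarz inequality then gives
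\begin{equation}\label{eq:lower}
\sum_i\E\,q_i^2\ge\frac{p^2}{4b}.
\end{equation}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
We have $\E\,q_i^2\le Cb\,p_i/n$ for every $i$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the measure of Lemma~\ref{lem:bochner} for $Q_i$. Then
\[
\E\,q_i^2=\int|\Pi|^2\,d\varrho,\qquad\Pi(\zeta)=\E_We^{i\zeta\cdot\one_W}.
\]
Represent $\zeta$ in $(-\pi,\pi]^n$, and put $\Lambda(\zeta)=1+|\zeta|^2+|\sum_k\zeta_k|$.

1. \emph{We have $|\Pi|\le C/\Lambda$.} Write
\[
\Pi(\zeta)=2\int_{1/4}^{3/4}e^{i\theta\sum\zeta_k}\prod_kg(\theta,\zeta_k)\,d\theta,\qquad
g(\theta,\eta)=(1-\theta)e^{-i\theta\eta}+\theta e^{i(1-\theta)\eta}.
\]
In this range $|g|\le e^{-c\eta^2}$ and $|\partial_\theta g|\le C\eta^2$. So the product and its $\theta$-derivative are $O(e^{-c|\zeta|^2/2})$. One integration by parts proves the claim.

2. \emph{If $i\notin W$ and $|W|>2b$, then $\int e^{2i\zeta\cdot\one_W}d\varrho=0$.} Since $\sum\zeta_k=0$ modulo $2\pi$, this integral is the probability that $\cP_W$ and $\cP_{W^c}$ both lie in $Q_i$. On that event, some $k\in W$ belongs to the large class of both partitions, while $i$ belongs to neither. By Proposition~\ref{prop:UP}, this has probability zero.

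3. \emph{For $R\ge1$ we have $\varrho\{\Lambda\le R\}\le CRb\,p_i/n$.} Put $M=\lfloor c_0n/(Rb)\rfloor$, where $c_0$ is a small constant. If $M=0$ there is nothing to prove. Otherwise order $[n]\setminus\{i\}$ uniformly at random, and let $W_l$ consist of the first $(2b+1)l$ elements, $0\le l<M$. By Step 2,
\begin{equation}\label{eq:chain}
\int\Big|\sum_{l<M}e^{2i\zeta\cdot\one_{W_l}}\Big|^2d\varrho=Mp_i.
\end{equation}
Suppose that $\Lambda(\zeta)\le R$. The proportion $\beta=|W_l|/(n-1)$ is at most $4c_0/R$. Hence, if $c_0$ is small enough,
\[
\E(\zeta\cdot\one_{W_l})^2\le\beta|\zeta|^2+\beta^2\Big(\sum_{k\ne i}\zeta_k\Big)^2\le\frac14.
\]
Each exponential in \eqref{eq:chain} therefore has expected real part at least $\frac12$. So the expected value of the integrand is at least $M^2/4$ on $\{\Lambda\le R\}$. This gives $\varrho\{\Lambda\le R\}\le4p_i/M$.

The lemma follows from Steps 1 and 3 by summing over dyadic values of $R$.
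\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
By \eqref{eq:lower} and Lemma~\ref{lem:upper}, $p^2/(4b)\le Cbp/n$. Hence $p\le Cb^2/n\le C(\log n)^2/n$.
\end{proof}

\section{Proof of Lemma~\ref{lem:compare}}\label{sec:compare}

Call a sequence of Hermitian forms $B$ on $\sigma_d$ \emph{slow} if it is uniformly bounded, is invariant under $K\cap L_d$, and satisfies
\begin{equation}\label{eq:slow}
|B(Zw,w')+B(w,Zw')|\le C|Z|\,\|w\|\,\|w'\|
\end{equation}
for $Z\in\fl_d$ and smooth vectors $w,w'$. We write $B(w)=B(w,w)$.

\begin{lemma}\label{lem:stage}
If $B$ is slow on $\sigma_{d-1}$, then $B(v_{d-1})=B(f_d\otimes v_d)+o(1)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:compare} assuming Lemma~\ref{lem:stage}]
We may take $F$ real. The form $B_0(w,w')=\int Fw\overline{w'}$ is slow on $\pi$. Let $g_d$ be the normalized Gaussian on $\bar\fn_d$ proportional to $\exp(-\sum c_\alpha x_\alpha^2/2h_d)$. Then $\|g_d-f_d\|\to0$.

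The number $c_\alpha$ depends only on the two blocks of $L_d$ that $\alpha$ joins. So $g_d$ is fixed by $\omega_d(K\cap L_d)$. Also $\|\omega_d(Z)g_d\|$ is bounded for $Z\in\fl_d$. By induction, the forms $B_d(w,w')=B_{d-1}(g_d\otimes w,g_d\otimes w')$ are therefore slow. Lemma~\ref{lem:stage} gives $B_{d-1}(v_{d-1})=B_d(v_d)+o(1)$. Hence $B_0(\varphi)=B_0(\psi)+o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stage}]
Put $h=h_d$ and $\fh=[\fl_{d-1},\fl_{d-1}]$. On $\fh$, the linear forms $h\lambda$ converge to some $\lambda^\infty$. In this proof $v=v_d$, and $\mathcal V_M$ refers to $\sigma_d$. Let $M_0=\lceil\log_2(1/h)\rceil$. By \eqref{eq:sph},
\begin{equation}\label{eq:small}
\sigma_d'(Z)=o(h^{-1})|Z|\quad\text{on }\mathcal V_{M_0},\qquad Z\in\fl_d.
\end{equation}
It suffices to prove the lemma along subsequences on which the weak limits below exist.

1. \emph{Fixed scale.} Realize $\sigma_{d-1}$ on sections over $\mathcal F=(K\cap L_{d-1})/(K\cap L_d)$. Each $u\in L^2(\mathcal F)$ gives a section $uv$, and $u=1$ gives $v_{d-1}$. For smooth $u$ and $Z\in\fh$, \eqref{eq:small} yields
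\[
hZ(uv)=ip_Zuv+o(1),\qquad p_Z(k)=\lambda^\infty(\Ad(k^{-1})Z).
\]
By \eqref{eq:slow}, the weak limit of the forms $B(uv,u'v)$ commutes with multiplication by each $p_Z$. These functions separate the points of $\mathcal F$, so the limit is a multiplication operator. It is invariant under $K\cap L_{d-1}$, so it is a scalar $\beta$. In particular, $B(v_{d-1})\to\beta$.

2. \emph{From a fixed scale to the scale $h^{1/2}$.} The map $k(x)=\exp(x-x^T)$, for small $x\in\bar\fn_d$, gives coordinates on $\mathcal F$. For $a$ supported near $0$ and $w\in\sigma_d$, let $[a,w]$ be the section whose value at $k(x)$ is $a(x)w$, times the Jacobian factor that makes its norm $\|a\|\,\|w\|$. For fixed $a\in C_c^\infty(\bar\fn_d)$, let $a_r$ be the $L^2$-isometric dilate proportional to $a(x/r)$. We take $h^{1/2}\le r\le r_0$, with $r_0$ small.

For $Z\in\fh$ write
\[
\Ad(k(x)^{-1})Z=k(x)^{-1}\partial_{V(x)}k(x)+Z^0(x)\pmod{\fn_d},
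\]
with $V(x)\in\bar\fn_d$ and $Z^0(x)\in\fl_d\cap\fh$ smooth and independent of $j$. Then $Z$ acts by $-\partial_{V(x)}+\sigma_d(Z^0(x))+O(1)$.

If $Z\in\fl_d\cap\fh$, then $V=O(x)$ and $Z^0=Z+O(x^2)$. If $Z=E_\alpha\in\fn_d$, then $V=O(x)$ and $Z^0=\sum_\gamma x_\gamma Z_{\alpha\gamma}+O(x^2)$. Here $Z_{\alpha\gamma}$ is the $\fl_d$-component of $[E_\alpha,E_{-\gamma}]$, and $\lambda(Z_{\alpha\gamma})=\ell_\alpha\delta_{\alpha\gamma}$. So, for unit vectors $w\in\mathcal V_{M_0}$,
\begin{align}
Z[a_r,w]&=[a_r,\sigma_d(Z)w]+O(r^2/h),\qquad Z\in\fl_d\cap\fh,\label{eq:a}\\
E_\alpha[a_r,w]&=\sum_\gamma[x_\gamma a_r,\sigma_d(Z_{\alpha\gamma})w]+O(r^2/h).\label{eq:b}
\end{align}
Since $v$ is fixed by $K\cap L_d$, we also have
\begin{equation}\label{eq:c}
(E_{-\alpha}-E_\alpha)[a_r,v]=-[\partial_\alpha a_r,v]+O(1).
\end{equation}

Fix test functions $a,a'$, and put
\[
C_\gamma(w)=B([x_\gamma a_r,v],[a_r',w])-B([a_r,v],[x_\gamma a_r',w]).
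\]
Apply \eqref{eq:slow} with $E_\alpha$, using \eqref{eq:b}. Then move $\sigma_d(Z_{\alpha\gamma})$ from $v$ to $w$, using \eqref{eq:slow} and \eqref{eq:a}. The result is
\[
\sum_\gamma C_\gamma\big(\sigma_d(Z_{\alpha\gamma})w\big)=O(r^2/h),\qquad\text{hence}\qquad
|C_\alpha(w)|\le Cr^2+Ch\sum_\gamma\big|C_\gamma\big(\sigma_d'(Z_{\alpha\gamma})w\big)\big|.
\]
Let $\epsilon_M$ be the largest norm of a $C_\alpha$ on $\mathcal V_M$. By \eqref{eq:small}, $\epsilon_M\le Cr^2+\frac12\epsilon_{M+1}$ for $M<M_0$ and large $j$. Trivially $\epsilon_{M_0}=O(r)$. Thus $\epsilon_0=O(r^2)$.

Write $\mathsf b(u,u')=B([u,v],[u',v])$. The bound on $\epsilon_0$, and \eqref{eq:c} together with \eqref{eq:slow}, give
\[
\mathsf b(x_\alpha a_r,a_r')-\mathsf b(a_r,x_\alpha a_r')=O(r^2),\qquad
\mathsf b(\partial_\alpha a_r,a_r')+\mathsf b(a_r,\partial_\alpha a_r')=O(1).
\]
Now $r\partial_\alpha a_r$ and $r^{-1}x_\alpha a_r$ are again dilates of fixed test functions. Therefore
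\[
\mathsf b(x_\alpha\partial_\alpha a_r,a_r)+\mathsf b(a_r,\partial_\alpha(x_\alpha a_r))=O(r).
\]
Since $r\partial_ra_r=-\frac12\sum_\alpha(x_\alpha\partial_\alpha+\partial_\alpha x_\alpha)a_r$, taking real parts gives $r\partial_r\mathsf b(a_r,a_r)=O(r)$. Integrate from $h^{1/2}$ to $r_0$, apply Step 1 at $r_0$, and let $r_0\to0$. We obtain
\begin{equation}\label{eq:planck}
B([a_r,v])\longrightarrow\beta\|a\|^2\qquad\text{for }r=h^{1/2}.
\end{equation}

3. \emph{Change of model.} Keep $r=h^{1/2}$. We have
\[
k(x)\in\exp\big(x+O(x^2)\big)\exp\big(Z_2(x)+O(x^3)\big)\exp\fn_d,
\]
where $Z_2$ is quadratic and the middle exponent lies in $\fl_d\cap\fh$. By \eqref{eq:small}, if $|x|=O(r)$, the middle factor acts on $v$ as $e^{i\lambda(Z_2(x))}$ up to $o(1)$. Hence, in the model $L^2(\bar\fn_d)\otimes\sigma_d$,
\[
[a_r,v]=\big(e^{i\lambda^\infty(Z_2)}a\big)_r\otimes v+o(1).
\]
Multiplication by $e^{i\lambda^\infty(Z_2)}$ is a norm-preserving bijection of $C_c^\infty(\bar\fn_d)$. So \eqref{eq:planck} gives $B(a_r\otimes v)\to\beta\|a\|^2$ for every test function $a$, and by density for every $a\in L^2(\bar\fn_d)$. Up to $o(1)$, the vector $f_d$ is of the form $a_r$ with $a$ a fixed unit vector. Thus $B(f_d\otimes v)\to\beta$, which is also the limit of $B(v_{d-1})$.
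\end{proof}

\begin{thebibliography}{BMMP26}

\bibitem[ADM24]{ADM24} J. Athreya, S. Dyatlov and N. Miller, \emph{Semiclassical measures for complex hyperbolic quotients}, arXiv:2402.06477.

\bibitem[AS13]{AS13} N. Anantharaman and L. Silberman, \emph{A Haar component for quantum limits on locally symmetric spaces}, Israel J. Math. 195 (2013), 393--447.

\bibitem[BMMP26]{BMMP26} F. Brumley, S. Marshall, J. Matz and C. Peterson, \emph{Quantum ergodicity in the Benjamini--Schramm limit for locally symmetric spaces}, arXiv:2604.01075.

\bibitem[Co25]{Co25} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025), 265--307.

\bibitem[DJ18]{DJ18} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018), 297--339.

\bibitem[DJN22]{DJN22} S. Dyatlov, L. Jin and S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022), 361--465.

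\bibitem[EK03]{EK03} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003), 1184--1221.

\bibitem[EKL06]{EKL06} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.

\bibitem[EL10]{EL10} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. 10 (2010), 155--241.

\bibitem[FN04]{FN04} F. Faure and S. Nonnenmacher, \emph{On the maximal scarring for quantum cat map eigenstates}, Comm. Math. Phys. 245 (2004), 201--214.

\bibitem[KM25]{KM25} E. Kim and N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.

\bibitem[Kn86]{Kn86} A. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.

\bibitem[No26]{No26} S. Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

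\bibitem[NV21]{NV21} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021), 1--209.

\bibitem[Si15]{Si15} L. Silberman, \emph{Quantum unique ergodicity on locally symmetric spaces: the degenerate lift}, Canad. Math. Bull. 58 (2015), 632--650.

\bibitem[SV07]{SV07} L. Silberman and A. Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. 17 (2007), 960--998.

\bibitem[SV19]{SV19} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, Contemp. Math. 739 (2019), 171--197.

\end{thebibliography}

\end{document}
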